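\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Div}{\mathrm{div}\,}
\newcommand{\pt}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title{Remark on the unconditional uniqueness for the planar Navier-Stokes and Keller-Segel equations in the space of finite measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The vorticity equation of a viscous incompressible fluid in $\R^2$ is studied in the scale invariant space of finite signed measures. The known uniqueness theorems in this space assume additional integrability of the vorticity for $t>0$. We remove this assumption. Every weak solution in the sense of Delort and Schochet with bounded total variation is smooth for $t>0$ and is determined by its initial value, whatever its size and sign. By the same method, weak solutions of the Keller-Segel equation are unique up to the blow-up time if the initial atoms are smaller than $8\pi$, and for all time if in addition the mass is at most $8\pi$. Consequently, the subcritical Keller-Segel particle system converges for general initial measures without extraction of a subsequence. The proof shares a splitting into small and bounded parts with the argument by which Okabe and Tsutsui obtained uniqueness in the weak $L^n$ space for $n\geq3$.
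\end{abstract}
\textbf{Key words:} Navier-Stokes equations, Keller-Segel equation, Unconditional uniqueness, Measures
\\
\textbf{MSC(2020):} 35Q30; 35A02; 35Q92; 76D03

%
\section{Introduction}
%
Let $E(x)=x/(2\pi|x|^2)$ and $x^\perp=(-x_2,x_1)$ for $x\in\R^2$. We study the Navier-Stokes equations in the plane, written for the vorticity,
\begin{equation*}\tag{V}
\left\{
\begin{split}
&\pt_t\omega-\Delta\omega+\Div(\omega u)=0,\quad u=(E*\omega)^\perp
\qquad\text{in }\R^2\times(0,T),\\
&\omega(\cdot,0)=\omega_0\qquad\text{in }\R^2,
\end{split}\right.
\end{equation*}
together with the parabolic-elliptic Keller-Segel equation
\begin{equation*}\tag{K-S}
\left\{
\begin{split}
&\pt_t\rho-\Delta\rho+\Div(\rho\nabla c)=0,\quad \nabla c=-E*\rho
\qquad\text{in }\R^2\times(0,T),\\
&\rho(\cdot,0)=\rho_0\qquad\text{in }\R^2.
\end{split}\right.
\end{equation*}
In (V), $\omega$ is the vorticity and $u$ is the velocity. In (K-S), $\rho\geq0$ is a density of cells and $c$ is the concentration of the attractant. The data $\omega_0$ and $\rho_0$ are finite measures. The space $\M$ of such measures is scale invariant for both problems.

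Since $E$ is odd, the nonlinear terms can be symmetrized, and then they make sense for every finite measure. This was observed by Delort \cite{Delort} and Schochet \cite{Schochet} for the vorticity equation, and by Senba and Suzuki \cite{SS} and Poupaud \cite{Poupaud} for (K-S). Thus there is a notion of weak solution in $L^\infty(0,T;\M)$ which asks for nothing else. In this paper we settle the question whether such a solution is unique.

For (V), global solutions with $\omega_0\in\M$ were constructed by Cottet \cite{Cottet} and by Giga, Miyakawa and Osada \cite{GMO}. Uniqueness was proved in \cite{GMO} and by Kato \cite{Kato} when the atomic part of $\omega_0$ is small, by Ben-Artzi \cite{BA} and Brezis \cite{Brezis} for $\omega_0\in L^1$, and by Gallay and Wayne \cite{GW} for a Dirac mass. Gallagher and Gallay \cite{GG} then treated all $\omega_0\in\M$. Their theorem concerns solutions in $C((0,T);L^1\cap L^\infty)$. Fournier, Hauray and Mischler \cite{FHM} and Barbu, R\"ockner and Zhang \cite{BRZ} proved uniqueness of distributional solutions under space-time integrability conditions on $\nabla\omega$ or on $\omega$. To the best of our knowledge, uniqueness without any such condition was open even for small solutions in $C([0,T];L^1)$.

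The results stated for the velocity do not cover this class. In the plane, the standard proofs of unconditional uniqueness require $u\in C([0,T];L^{2,1})$; see Radu \cite{Radu} for a recent study in Lorentz spaces. The velocity of an $L^1$ vorticity need not belong to $L^{2,q}_{loc}$ for any $q<\infty$. Moreover, uniqueness is known to fail in several nearby classes. On the two-dimensional torus it fails in $C([0,T];L^p)$ for $p<2$, by Cheskidov and Luo \cite{CL2}, and in Besov spaces of negative order, by Cheskidov and Hou \cite{CH}. For $n\geq3$, Fujii \cite{Fujii} showed that it fails in critical spaces slightly larger than $L^n$.

For (K-S) the situation is similar. Blanchet, Dolbeault and Perthame \cite{BDP} constructed global free energy solutions of mass less than $8\pi$, and Ega\~na Fern\'andez and Mischler \cite{EM} proved their uniqueness. Bedrossian and Masmoudi \cite{BM} proved existence and uniqueness of mild solutions for measures whose atoms are smaller than $8\pi$. Wei \cite{Wei} showed that the mild solution with $L^1$ data is global exactly when the mass is at most $8\pi$. On the other hand, the solutions of Fournier and Tardy \cite{FT}, and those obtained from the particle system by Fournier and Jourdain \cite{FJ} and Tardy \cite{Tardy}, are weak solutions which were not known to lie in these uniqueness classes. For this reason the convergence in \cite{FJ,Tardy} holds along subsequences only. Bresch, Jabin and Wang \cite{BJW} obtained full, quantitative convergence, but on the torus and for regular data.

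A related uniqueness question is treated in the work of Okabe and Tsutsui \cite{OT} on the Navier-Stokes equations in $L^{n,\infty}(\R^n)$, $n\geq3$; see also Zhan \cite{Zhan}. They too face a situation in which the critical norm is the only available one. They estimate the nonlinear term by the $K$-method of Meyer \cite{Meyer}. They obtain smallness from the subspace $\widetilde L^{n,\infty}$ of fields which are the sum of a small field and a bounded one. And they observe that continuity in time can force a solution into a good subspace. Their estimates are not available for $n=2$, because the product of two functions in $L^{2,\infty}$ need not be locally integrable. Our proof, which also uses a splitting into small and bounded parts, has three steps.

Firstly, the field $b=E*\mu$ of a measure $\mu$ belongs to $\widetilde L^{2,\infty}$ exactly when $\mu$ has no atom. Thus the required smallness is the smallness of the mass in small discs.

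Secondly, we split $b$ according to the $K$-functional of the couple $(L^2,\dot H^1)$, that is, by the resolvent of the Laplacian. In place of Meyer's estimate of the Duhamel term, we prove an energy estimate for the resolvent of $\mu$ which is uniform in the parameter. It works because the nonlinear term, written as a stress, sees only the trace-free part of the Hessian of a test function. For the kernel of $(1-\Delta)^{-2}$ this part is bounded, although the Laplacian has a logarithmic singularity. This gives a regularity criterion for signed measures, Theorem \ref{thm;criterion}.

Finally, we show that a solution of (V) has no atom at a positive time at which its total variation is continuous. Baire's theorem then excludes singular times altogether. For (K-S), positivity takes the place of this continuity.

Several tools come from other sources. Testing an equation with the resolvent of the solution goes back to Brezis and Crandall \cite{BC}, and the final differential inequality is that of Nash \cite{Nash}. Lemma \ref{lem;finite} is a relative of the two-particle moment estimates of \cite{FJ,FT,Tardy}. Localized second moments are a standard tool for (K-S), see \cite{SS}. Once regularity is established, we identify the solution by the theorems of \cite{GG} and \cite{BM}.

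\medskip
The plan of the paper is as follows. Section 2 contains the definitions and the theorems. Section 3 collects facts on measures and on mild solutions, and proves the critical estimate. Theorem \ref{thm;criterion} is proved in Section 4. In Section 5 we show that atoms cannot form. The proofs for (V) and (K-S) are completed in Sections 6 and 7.

%
\section{Results}
%
We first fix the notation. All function spaces are taken over $\R^2$. We write $\|\cdot\|_p$ and $\|\cdot\|_{p,q}$ for the Lebesgue and Lorentz norms, and $\widetilde L^{2,\infty}$ for the closure of $L^{2,\infty}\cap L^\infty$ in $L^{2,\infty}$. The space $C_b^\infty$ consists of the smooth functions which are bounded together with all their derivatives. Matrices are measured in the operator norm. We denote by $B(x,R)$ the open disc and put $B_R=B(0,R)$.

The space $\M$ of finite signed Borel measures is the dual of the continuous functions vanishing at infinity, and $\M_+$ is its positive cone. For $\mu=\mu^+-\mu^-\in\M$ we put
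\begin{equation*}
\la\mu,\phi\ra=\int\phi\,d\mu,\qquad \|\mu\|=|\mu|(\R^2),\qquad
m_R(\mu)=\sup_{x\in\R^2}|\mu|\bigl(B(x,R)\bigr).
\end{equation*}
A measure with a density is identified with that density.

Both equations have the form
\begin{equation*}
\pt_t\mu-\Delta\mu+\Div(\mu Ab)=0,\qquad b=E*\mu,
\end{equation*}
where
\begin{equation*}
Ax=x^\perp,\ \ \kappa=0\quad\text{for (V)},\qquad\qquad
Ax=-x,\ \ \kappa=1\quad\text{for (K-S)}.
\end{equation*}
The number $\kappa$ will serve to treat the two cases together. For $\phi\in C_b^\infty$ we define the bounded Borel function
\begin{equation*}
H_\phi(x,y)=\frac12AE(x-y)\cdot\bigl(\nabla\phi(x)-\nabla\phi(y)\bigr)\quad(x\neq y),
\qquad H_\phi(x,x)=0,
\end{equation*}
and we put $Q_\phi(\mu)=\iint H_\phi(x,y)\,d\mu(x)d\mu(y)$.

\begin{definition}[Weak solution]\label{def;weak}
A bounded, weakly $*$ continuous map $\mu:[t_0,t_1]\to\M$ is a weak solution of (V) or (K-S) if
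\begin{equation*}\tag{W}
\la\mu(t),\phi\ra-\la\mu(s),\phi\ra
=\int_s^t\Bigl(\la\mu(\sigma),\Delta\phi\ra+Q_\phi\bigl(\mu(\sigma)\bigr)\Bigr)d\sigma
\end{equation*}
for all $\phi\in C_0^\infty$ and $t_0\leq s\leq t\leq t_1$. In the case of (K-S) we also require $\mu(t)\in\M_+$.
\end{definition}

\begin{remark}\rm
(i) The continuity is not a restriction. Suppose that $\mu\in L^\infty(t_0,t_1;\M)$ satisfies (W) in the sense of distributions in time. Then each $\la\mu(\cdot),\phi\ra$ is Lipschitz, and $\mu$ has a weakly $*$ continuous representative.

(ii) Let $u\in L^2_{loc}(\R^2\times[0,T])$ be a distributional solution of the Navier-Stokes equations with $u=(E*\omega)^\perp$ and $\omega\in L^\infty(0,T;\M)$. Testing with $(\nabla\phi)^\perp$ and using Lemma \ref{lem;stress} below, we see that $\omega$ is a weak solution of (V).
\end{remark}

\begin{theorem}\label{thm;NS}
Let $\omega_0\in\M$ and $0<T<\infty$. Then (V) has exactly one weak solution $\omega$ on $[0,T]$ with $\omega(0)=\omega_0$. It is smooth in $\R^2\times(0,T]$, belongs to $C\bigl((0,T]\,;\,L^1\cap L^\infty\bigr)$, and satisfies $\|\omega(t)\|_1\leq\|\omega_0\|$ for $0<t\leq T$.
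\end{theorem}

\begin{remark}\rm
(i) Existence is known \cite{Cottet,GMO}. The new assertion is that every weak solution is the one of \cite{GMO,GG}. In particular, uniqueness holds in $C([0,T];L^1)$ and in $L^\infty(0,T;L^1)$. We assume no sign, no smallness, no energy or enstrophy bound, and no monotonicity of $\|\omega(t)\|$.

(ii) One cannot expect to replace the bound in time by integrability in time. On the torus, Cheskidov and Luo \cite{CL1} constructed non-unique solutions whose vorticity is in $L^1(0,T;L^q)$, for any given $q<\infty$.
\end{remark}

To state the result for (K-S), we recall the solution class of \cite{BM}.

\begin{definition}[Mild solution]\label{def;mild}
A weakly $*$ continuous map $\rho:[0,T]\to\M_+$ is a mild solution of (K-S) if $\sup\limits_{0<t\leq T}t^{1/4}\|\rho(t)\|_{4/3}<\infty$ and if $\mu=\rho$ satisfies
\begin{equation*}\tag{IE}
\mu(t)=e^{(t-s)\Delta}\mu(s)-\int_s^t\Div e^{(t-\sigma)\Delta}(\mu Ab)(\sigma)\,d\sigma
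\end{equation*}
for $s=0$ and $0<t\leq T$.
\end{definition}

\begin{theorem}\label{thm;KS}
Let $\rho_0\in\M_+$ satisfy $\rho_0(\{x\})<8\pi$ for all $x\in\R^2$. Let $\bar\rho$ be the mild solution of (K-S) with $\bar\rho(0)=\rho_0$, on its maximal interval $[0,T^*)$.

(i) Every weak solution $\rho$ of (K-S) on $[0,T]$ with $\rho(0)=\rho_0$ coincides with $\bar\rho$ on $[0,T]\cap[0,T^*)$, and is smooth there for $t>0$.

(ii) If $\|\rho_0\|\leq8\pi$, then $T^*=\infty$. Hence $\bar\rho$ is the only global weak solution with initial value $\rho_0$.
\end{theorem}

\begin{remark}\rm
For $\|\rho_0\|\leq8\pi$ the hypothesis excludes only the measures $8\pi\delta_x$. The equality $T^*=\infty$ is essentially known \cite{Wei}; we include a proof because it takes only a few lines here. We make no claim about data with an atom of mass at least $8\pi$, or about continuation beyond $T^*$.
\end{remark}

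Let $M=\|\rho_0\|$ and let $W^1,\dots,W^N$ be independent planar Brownian motions. Consider the particle system and its empirical measure,
\begin{equation*}
dX^i_t=\sqrt2\,dW^i_t-\frac MN\sum_{j\neq i}E(X^i_t-X^j_t)\,dt,
\qquad \rho^N(t)=\frac MN\sum_{i=1}^N\delta_{X^i_t}.
\end{equation*}
We give $\M_+$ the narrow topology, and consider the following property.
\begin{itemize}
\item[(T)] The laws of $\rho^N$ are tight in $C\bigl([0,\infty)\,;\,\M_+\bigr)$, and every limit law is concentrated on weak solutions of (K-S) with initial value $\rho_0$.
\end{itemize}
Up to a rescaling of time and mass, Tardy \cite{Tardy} proved (T) for every $0<M<8\pi$ and for the exchangeable initial laws admitted there, provided that $\rho^N(0)\to\rho_0$ in probability. No regularity of $\rho_0$ is required.

\begin{corollary}\label{cor;chaos}
Let $\rho_0$ be as in (ii) of Theorem \ref{thm;KS}, and suppose (T). Then the whole sequence $\rho^N$ converges to $\bar\rho$ in probability in $C\bigl([0,\infty)\,;\,\M_+\bigr)$. In particular, this is so in the subcritical setting of \cite{Tardy}.
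\end{corollary}

Both theorems rest on the following criterion.

\begin{theorem}\label{thm;criterion}
There are absolute constants $\ep_0>0$ and $C>0$ with the following property. Let $\mu$ be a weak solution of (V) or (K-S) on $[t_0,t_1]$. Suppose that, for some $M,R>0$,
\begin{equation}\label{eq;small}
\|\mu(t)\|\leq M\quad\text{and}\quad m_R\bigl(\mu(t)\bigr)\leq\ep_0
\qquad\text{for }t_0\leq t\leq t_1.
\end{equation}
Then $\mu(t)\in L^2$ for $t_0<t\leq t_1$, and
\begin{equation}\label{eq;L2}
\|\mu(t)\|_2^2\leq CM^2\Bigl(\frac1{t-t_0}+\frac{M^2}{R^2}\Bigr).
\end{equation}
\end{theorem}

\begin{remark}\rm
By the proof of Lemma \ref{lem;atoms}, the condition \eqref{eq;small} splits $E*\mu(t)$, uniformly in $t$, into a bounded field and a field of size $C(\ep_0M)^{1/2}$ in $L^{2,\infty}$. It plays the role that the class $BC\bigl([0,T)\,;\,\widetilde L^{n,\infty}\bigr)$ plays in \cite{OT}.
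\end{remark}

%
\section{Preliminaries}
%
Throughout, $\chi\in C_0^\infty(B_2)$ is a fixed function with $0\leq\chi\leq1$ and $\chi=1$ on $B_1$, and $\chi_r(x)=\chi(x/r)$. We let $\mathcal S_R$ be a tiling of $\R^2$ by squares $S$ of side $R$, and $S^*$ the square of side $3R$ concentric with $S$. The $S^*$ have bounded overlap, and $|\mu|(S^*)\leq Cm_R(\mu)$.

\subsection{Finite measures and the weak $L^2$ space}
Since $E\in L^{2,\infty}$, we have $\bigl\||E|*|\mu|\bigr\|_{2,\infty}\leq C\|\mu\|$. The field $b=E*\mu$ is curl-free and satisfies $\Div b=\mu$. The role of the atomic part in the next lemma is familiar from \cite{GMO}.

\begin{lemma}\label{lem;atoms}
Let $\mu\in\M$.

(i) $m_R(\mu)$ decreases to $\max_x|\mu|(\{x\})$ as $R\searrow0$.

(ii) $E*\mu\in\widetilde L^{2,\infty}$ if and only if $\mu$ has no atom.
\end{lemma}
\begin{proof}
(i) Suppose $|\mu|(B(x_k,R_k))\geq a>0$ with $R_k\to0$. Since $\mu$ is finite, $\{x_k\}$ is bounded, and any limit point $x$ satisfies $|\mu|(\{x\})\geq a$. This gives one inequality, and the other is obvious.

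(ii) Write $b=b_1+b_2$ with $b_1=(1_{B_R}E)*\mu$. Then $\|b_2\|_\infty\leq\|\mu\|/(2\pi R)$. On $S\in\mathcal S_R$ we have $|b_1|\leq|E|*(1_{S^*}|\mu|)$. Hence, for all $a>0$,
\begin{equation*}
a^2\bigl|\{|b_1|>a\}\bigr|\leq C\sum_S|\mu|(S^*)^2\leq Cm_R(\mu)\|\mu\|.
\end{equation*}
If $\mu$ has no atom, the right-hand side tends to zero with $R$, so $b\in\widetilde L^{2,\infty}$. For the converse we use
\begin{equation}\label{eq;atom}
\mu(\{x_0\})=-\lim_{r\to0}\int b(x)\cdot\nabla\chi_r(x-x_0)\,dx.
\end{equation}
The norm $\|\nabla\chi_r\|_{2,1}$ does not depend on $r$, while $\|\nabla\chi_r\|_1\to0$. So the limit vanishes when $b\in\widetilde L^{2,\infty}$.
\end{proof}

\begin{lemma}\label{lem;strict}
Suppose that $\mu_k\to\mu$ weakly $*$ in $\M$ and $\limsup\|\mu_k\|\leq\|\mu\|$. Then $\limsup\mu_k^\pm(F)\leq\mu^\pm(F)$ for every closed set $F\subset\R^2$.
\end{lemma}
\begin{proof}
For an open set $U$, the number $\mu^\pm(U)$ is the supremum of $\pm\la\mu,\phi\ra$ over $\phi\in C_0^\infty(U)$ with $0\leq\phi\leq1$. Hence $\liminf\mu_k^\pm(U)\geq\mu^\pm(U)$. Now use $\mu_k^\pm(F)=\|\mu_k\|-\mu_k^\mp(\R^2)-\mu_k^\pm(\R^2\setminus F)$.
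\end{proof}

\subsection{Weak solutions and mild solutions}
We denote the trace-free Hessian by
\begin{equation*}
D\phi=\nabla^2\phi-\tfrac12(\Delta\phi)I.
\end{equation*}
For $x\neq y$ put $e=(x-y)/|x-y|$ and $x_\theta=y+\theta(x-y)$. Since $Ae\cdot e=-\kappa$, we have
\begin{equation}\label{eq;H}
\begin{split}
H_\phi(x,y)&=\frac1{4\pi}\int_0^1Ae\cdot\nabla^2\phi(x_\theta)e\,d\theta\\
&=\frac1{4\pi}\int_0^1Ae\cdot D\phi(x_\theta)e\,d\theta
-\frac\kappa{8\pi}\int_0^1\Delta\phi(x_\theta)\,d\theta.
\end{split}
\end{equation}
In particular $|H_\phi|\leq\|\nabla^2\phi\|_\infty/(4\pi)$. Applying (W) to $\chi_L\phi$ and letting $L\to\infty$, we see by dominated convergence that (W) holds for all $\phi\in C_b^\infty$. Thus a weak solution with $\|\mu(t)\|\leq M$ conserves $\mu(t)(\R^2)$ and satisfies
\begin{equation}\label{eq;lip}
|\la\mu(t)-\mu(s),\phi\ra|\leq(2M+M^2)\|\nabla^2\phi\|_\infty|t-s|,\qquad\phi\in C_b^\infty.
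\end{equation}
The class of weak solutions is invariant under translations and under the mass preserving scaling $\mu(x,t)\mapsto r^2\mu(rx,r^2t)$. For (V) it is also invariant under $\omega(x_1,x_2,t)\mapsto-\omega(x_1,-x_2,t)$.

\begin{lemma}\label{lem;mild}
Let $\mu:[t_0,t_1]\to\M$ be bounded and weakly $*$ continuous, and nonnegative in the case of (K-S).

(i) Suppose $\int_{t_0}^{t_1}\|\mu\|_{4/3}^2\,dt<\infty$. Then $\mu$ is a weak solution if and only if (IE) holds for $s=t_0$ and $t_0<t\leq t_1$. In this case (IE) holds for all $t_0\leq s<t\leq t_1$.

(ii) If $\mu$ is a weak solution and $\sup_t\|\mu(t)\|_2<\infty$, then $\mu\in C\bigl((t_0,t_1]\,;\,L^1\cap L^\infty\bigr)$, and $\mu$ is smooth for $t>t_0$.
\end{lemma}
\begin{proof}
(i) Put $F=\mu Ab$. The Hardy-Littlewood-Sobolev inequality gives $\bigl\||E|*|\mu|\bigr\|_4\leq C\|\mu\|_{4/3}$. Hence $F\in L^1(t_0,t_1;L^1)$, and Fubini's theorem gives $Q_\phi(\mu)=\int F\cdot\nabla\phi\,dx$. So (W) is the heat equation with the source $-\Div F$. Taking the Fourier transform in $x$, we see that it is equivalent to (IE).

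(ii) Here $b$ is bounded in $L^4\cap L^6$, so $F$ is bounded in $L^1\cap L^{3/2}$. The norm of $\nabla e^{t\Delta}$ is $O(t^{-1/2})$ on $L^1$, and it is $O(t^{-5/6})$ both from $L^{3/2}$ to $L^3$ and from $L^3$ to $L^\infty$. By (IE), $\mu$ is bounded in $L^3$ away from $t_0$. There $b$ is bounded in $L^\infty$, and $F$ is bounded in $L^1\cap L^3$. A second use of (IE) gives the continuity in $L^1\cap L^\infty$. Smoothness follows by the usual parabolic bootstrap.
\end{proof}

We shall use the following two known results.

\begin{proposition}[{\cite{Cottet,GMO}, \cite[Theorems 1.1 and 1.2]{GG}}]\label{prop;GG}
For every $\omega_0\in\M$ there is a solution $\bar\omega\in C\bigl((0,\infty)\,;\,L^1\cap L^\infty\bigr)$ of (V), in the sense of (IE) for $0<s<t$, such that $\|\bar\omega(t)\|_1\leq\|\omega_0\|$ for $t>0$ and $\bar\omega(t)\to\omega_0$ weakly $*$ as $t\searrow0$. Any solution in $C\bigl((0,T)\,;\,L^1\cap L^\infty\bigr)$ which is bounded in $L^1$ and tends to $\omega_0$ weakly $*$ as $t\searrow0$ coincides with $\bar\omega$ on $(0,T)$.
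\end{proposition}

\begin{proposition}[\cite{BM}]\label{prop;BM}
Let $\rho_0\in\M_+$ satisfy $\rho_0(\{x\})<8\pi$ for all $x$. Then (K-S) has a mild solution with initial value $\rho_0$ on some interval $[0,T]$, and any two such mild solutions coincide near $t=0$.
\end{proposition}

By Lemma \ref{lem;mild}, the solutions in both propositions are weak solutions. For $\bar\omega$ one lets $s\searrow0$ in (W).

\subsection{Critical estimate}
For $\lambda>0$ let $J_\lambda=(1-\lambda^{-2}\Delta)^{-1}$, and let $p_t$ be the heat kernel. The kernels of $J_\lambda$ and $J_\lambda^2$ are
\begin{equation*}
G_\lambda=\lambda^2\int_0^\infty e^{-\lambda^2s}p_s\,ds,\qquad
\Gamma_\lambda=\lambda^4\int_0^\infty se^{-\lambda^2s}p_s\,ds.
\end{equation*}
Both are radial probability densities. Moreover, $G_\lambda\in L^p$ for $1\leq p<\infty$, and $\|G_\lambda\|_2=C\lambda$. For $\mu\in\M$ we put
\begin{equation}\label{eq;split}
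h=J_\lambda\mu,\qquad b=E*\mu=v+z,\qquad v=E*h,\qquad z=-\lambda^{-2}\nabla h.
\end{equation}
The identity $b=v+z$ follows from $E=E*G_\lambda-\lambda^{-2}\nabla G_\lambda$. When $z\in L^2$, this is the decomposition of $b$ which minimizes $\|z\|_2^2+\lambda^{-2}\|\nabla v\|_2^2$. In other words, it realizes the quadratic $K$-functional of $(L^2,\dot H^1)$.

\begin{lemma}\label{lem;kernel}
Let $\mu\in\M$ with $\|\mu\|\leq M$, and let $\lambda R\geq1$. Then
\begin{equation*}
\|DJ_\lambda^2\mu\|_\infty\leq C\lambda^4m_R(\mu),\qquad
\|v\|_\infty\leq C\lambda\,m_R(\mu)+\frac{M}{2\pi R}.
\end{equation*}
\end{lemma}
\begin{proof}
We have $|Dp_s(x)|=|x|^2p_s(x)/(8s^2)$ and $s+\frac{|x|^2}{4s}\geq\frac{|x|}2+\frac{|x|^2}{8s}$. Therefore
\begin{equation*}
|D\Gamma_1(x)|\leq\frac{e^{-|x|/2}}{32\pi}\int_0^\infty\frac{|x|^2}{s^2}e^{-|x|^2/(8s)}\,ds
=\frac{e^{-|x|/2}}{4\pi}.
\end{equation*}
By scaling, $|D\Gamma_\lambda(x)|\leq C\lambda^4e^{-\lambda|x|/2}$. Summing over the squares of $\mathcal S_{1/\lambda}$ and using $m_{1/\lambda}\leq m_R$, we obtain the first bound.

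Since $G_\lambda$ is radial, $E*G_\lambda(x)=E(x)\int_{B_{|x|}}G_\lambda\,dy$. The last integral is at most $\min\{1,\sqrt\pi|x|\,\|G_\lambda\|_2\}$. Thus $|E*G_\lambda(x)|\leq\min\{C\lambda,(2\pi|x|)^{-1}\}$. We use the first of these bounds for $|x|<R$ and the second for $|x|\geq R$.
\end{proof}

For two vector fields $a,a'$ put $\mathcal B_\phi(a,a')=-\int Aa\cdot(D\phi)a'\,dx$. The next lemma is the equivalence between the symmetrized form and the stress form of the nonlinear term; compare \cite{Delort,Schochet}.

\begin{lemma}\label{lem;stress}
Let $\mu\in\M$ and $b=E*\mu$. Suppose either that $b\in L^2+L^\infty$ and $\phi\in C_b^\infty\cap W^{2,1}$, or that $b\in L^2_{loc}$ and $\phi\in C_0^\infty$. Then $Q_\phi(\mu)=\mathcal B_\phi(b,b)$.
\end{lemma}
\begin{proof}
Let $\mu_\eta=e^{\eta\Delta}\mu$ and $b_\eta=e^{\eta\Delta}b\in C_b^\infty$. As $b_\eta$ is curl-free, we have $\mu_\eta b_\eta=\Div\bigl(b_\eta\otimes b_\eta-\frac12|b_\eta|^2I\bigr)$. Hence
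\begin{equation*}
Q_\phi(\mu_\eta)=\int\mu_\eta Ab_\eta\cdot\nabla\phi\,dx
=-\int\Bigl(Ab_\eta\cdot(\nabla^2\phi)b_\eta-\frac12|b_\eta|^2\,\mathrm{tr}(A^{T}\nabla^2\phi)\Bigr)dx.
\end{equation*}
For both choices of $A$ the right-hand side equals $\mathcal B_\phi(b_\eta,b_\eta)$. Under either hypothesis it tends to $\mathcal B_\phi(b,b)$ as $\eta\to0$.

The integral in \eqref{eq;atom} is at most $C\|b\|_{L^2(B(x_0,2r))}$, so $\mu$ has no atom. Thus the diagonal is a null set for $|\mu|\otimes|\mu|$. The mollifications of $H_\phi$ are uniformly bounded and converge to $H_\phi$ off the diagonal. Therefore $Q_\phi(\mu_\eta)\to Q_\phi(\mu)$.
\end{proof}

The following lemma replaces the bilinear estimate of \cite{Meyer} used in \cite{OT}.

\begin{lemma}\label{lem;critical}
There is an absolute constant $C_0$ with the following property. Let $\mu\in\M$ with $\|\mu\|\leq M$, let $\lambda R\geq1$, and suppose that $h=J_\lambda\mu$ satisfies $\nabla h\in L^2$. Then for every $\delta>0$ the function $\phi=e^{2\delta\Delta}J_\lambda h$ satisfies
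\begin{equation*}
|Q_\phi(\mu)|\leq C_0\Bigl(m_R(\mu)+\frac M{\lambda R}\Bigr)\|\nabla h\|_2^2
+C_0\frac MR\|h\|_2\|\nabla h\|_2.
\end{equation*}
\end{lemma}
\begin{proof}
Write $m=m_R(\mu)$. The function $\phi$ is the convolution of $\mu$ with a Schwartz function, so $\phi\in C_b^\infty\cap W^{2,1}$. In \eqref{eq;split} we have $v\in L^\infty$ and $z\in L^2$. By Lemma \ref{lem;stress},
\begin{equation*}
Q_\phi(\mu)=\mathcal B_\phi(z,z)+\mathcal B_\phi(v,z)+\mathcal B_\phi(z,v)+\mathcal B_\phi(v,v).
\end{equation*}
Lemma \ref{lem;kernel} and Plancherel's theorem give
\begin{equation*}
\|D\phi\|_\infty\leq C\lambda^4m,\qquad
\|D\phi\|_2\leq C\lambda\|\nabla h\|_2,\qquad
\|\nabla\phi\|_2\leq\|\nabla h\|_2.
\end{equation*}
Since $\|z\|_2=\lambda^{-2}\|\nabla h\|_2$, it follows that
\begin{equation*}
|\mathcal B_\phi(z,z)|\leq\|D\phi\|_\infty\|z\|_2^2\leq Cm\|\nabla h\|_2^2
\end{equation*}
and
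\begin{equation*}
|\mathcal B_\phi(v,z)|+|\mathcal B_\phi(z,v)|\leq2\|v\|_\infty\|z\|_2\|D\phi\|_2
\leq C\Bigl(m+\frac M{\lambda R}\Bigr)\|\nabla h\|_2^2.
\end{equation*}
For the last term we apply Lemma \ref{lem;stress} to the measure $h\,dx$. This gives
\begin{equation*}
|\mathcal B_\phi(v,v)|=|Q_\phi(h)|=\Bigl|\int hAv\cdot\nabla\phi\,dx\Bigr|
\leq\|hv\|_2\|\nabla h\|_2.
\end{equation*}

It remains to estimate $\|hv\|_2$. Split $v=v_1+v_2$ with $v_1=(1_{B_R}E)*h$. Then $\|v_2\|_\infty\leq M/(2\pi R)$. For $S\in\mathcal S_R$ put $X_S=\|\nabla h\|_{L^2(S^*)}+R^{-1}\|h\|_{L^2(S^*)}$. The Gagliardo-Nirenberg inequality on $S^*$ reads
\begin{equation*}
\|h\|_{L^p(S^*)}\leq C_p\|h\|_{L^1(S^*)}^{1/p}X_S^{1-1/p},\qquad1<p<\infty.
\end{equation*}
Since $G_\lambda$ is a probability density, $m_R(h)\leq m$, and so $\|h\|_{L^1(S^*)}\leq Cm$. On $S$ we have $|v_1|\leq|E|*(1_{S^*}|h|)$. The Hardy-Littlewood-Sobolev inequality now yields
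\begin{equation*}
\|hv_1\|_{L^2(S)}\leq\|h\|_{L^4(S)}\|v_1\|_{L^4(S)}
\leq C\|h\|_{L^4(S^*)}\|h\|_{L^{4/3}(S^*)}\leq CmX_S.
\end{equation*}
We square, sum over $S$, and use $m\leq M$. The result is
\begin{equation*}
\|hv\|_2\leq Cm\|\nabla h\|_2+C\frac MR\|h\|_2,
\end{equation*}
which proves the lemma.
\end{proof}

%
\section{Proof of Theorem \ref{thm;criterion}}
%
We put $\ep_0=\min\{4\pi,1/(8C_0)\}$. Let $\mu$ be a weak solution which satisfies \eqref{eq;small}, and fix
\begin{equation*}
\lambda\geq\frac{\max\{1,8C_0M\}}R.
\end{equation*}
For $\delta>0$ we set
\begin{equation*}
h(t)=J_\lambda\mu(t),\qquad h_\delta(t)=e^{\delta\Delta}h(t),\qquad
\phi_\delta(t)=e^{2\delta\Delta}J_\lambda^2\mu(t).
\end{equation*}
Note that $\|h_\delta(t)\|_2\leq\|h(t)\|_2\leq C\lambda M$.

The operator $e^{\delta\Delta}J_\lambda$ is the convolution with an even Schwartz function $k$. For $f\in L^2$ we may therefore take $\phi=k*f$ in (W). The integrand is then a linear functional of $f$, bounded on $L^2$ uniformly in time. Hence $h_\delta$ is Lipschitz with values in $L^2$, and for almost every $t$,
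\begin{equation*}
\int\pt_th_\delta\,f\,dx=\la\mu,\Delta k*f\ra+Q_{k*f}(\mu)\qquad\text{for all }f\in L^2.
\end{equation*}
The choice $f=h_\delta(t)$ gives
\begin{equation}\label{eq;identity}
\frac12\frac d{dt}\|h_\delta\|_2^2+\|\nabla h_\delta\|_2^2=Q_{\phi_\delta}(\mu)
\qquad\text{for a.e. }t.
\end{equation}
We use \eqref{eq;identity} twice. The symmetrized form of $Q$ shows that the dissipation is finite for fixed $\lambda$. The stress form then gives a bound which is independent of $\lambda$.

\subsection{Finiteness of the dissipation}
\begin{lemma}\label{lem;finite}
It holds that $\int_{t_0}^{t_1}\|\nabla h(t)\|_2^2\,dt<\infty$.
\end{lemma}
\begin{proof}
In this proof $C_*$ denotes constants which may depend on $\lambda$, $M$ and $R$, but not on $\delta$ or $t$. It suffices to show that
\begin{equation}\label{eq;crude}
Q_{\phi_\delta}(\mu)\leq\frac12\|\nabla h_\delta\|_2^2+C_*.
\end{equation}
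Indeed, \eqref{eq;identity} then bounds $\int_{t_0}^{t_1}\|\nabla h_\delta\|_2^2\,dt$ uniformly in $\delta$, and we conclude by monotone convergence.

By Lemma \ref{lem;kernel}, $\|D\phi_\delta\|_\infty\leq C_*$. So the first term in the last line of \eqref{eq;H} contributes at most $C_*$ to $Q_{\phi_\delta}(\mu)$. For (V) there is no other term, and \eqref{eq;crude} is proved.

For (K-S) we have $\mu\geq0$. Put $g=e^{2\delta\Delta}G_\lambda$. From $-\Delta J_\lambda=\lambda^2(1-J_\lambda)$ we get $-\Delta\phi_\delta=\lambda^2(g*\mu-\phi_\delta)$. Since $\phi_\delta\geq0$, \eqref{eq;H} gives
\begin{equation}\label{eq;triple}
Q_{\phi_\delta}(\mu)\leq C_*+\frac{\lambda^2}{8\pi}
\iiint_{x\neq y}\int_0^1g(x_\theta-w)\,d\theta\,d\mu(x)d\mu(y)d\mu(w).
\end{equation}
Pairing the same identity with $\mu$, we also obtain
\begin{equation}\label{eq;pair}
\lambda^2\iint g(x-w)\,d\mu(x)d\mu(w)=\|\nabla h_\delta\|_2^2+\lambda^2\|h_\delta\|_2^2
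\leq\|\nabla h_\delta\|_2^2+C_*.
\end{equation}
The function $g$ is a radially decreasing probability density, and we write $g(r)$ for its profile. Thus $g(R)\leq1/(\pi R^2)$. Moreover,
\begin{equation*}
|g'(r)|\leq\lambda^2\int_0^\infty|\pt_rp_s(r)|\,ds=\frac{\lambda^2}{2\pi r}.
\end{equation*}
Let $x\neq y$ and $d=\max\{|x-w|,|y-w|\}>0$. Then $|x_\theta-w|\leq d$, and hence
\begin{equation*}
g(x_\theta-w)\leq g(d)+\frac{\lambda^2}{2\pi}\log\frac d{|x_\theta-w|}.
\end{equation*}
To integrate the logarithm we may assume, by symmetry, that $d=|y-w|$. Projecting $x_\theta-w$ onto the direction of $y-w$, we find $|x_\theta-w|\geq d\,|1-a\theta|$ for some $0\leq a\leq2$. For every such $a$ we have $\int_0^1\log\frac1{|1-a\theta|}\,d\theta\leq2$. Therefore
\begin{equation*}
\int_0^1g(x_\theta-w)\,d\theta\leq g(d)+\frac{\lambda^2}\pi
\leq1_{B_R}(y-w)\,g(x-w)+C_*.
\end{equation*}
We insert this in \eqref{eq;triple} and integrate first in $y$. By \eqref{eq;pair},
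\begin{equation*}
Q_{\phi_\delta}(\mu)\leq\frac{m_R(\mu)}{8\pi}\|\nabla h_\delta\|_2^2+C_*.
\end{equation*}
Since $m_R(\mu)\leq4\pi$, this is \eqref{eq;crude}.
\end{proof}

\subsection{A bound independent of $\lambda$}
Put $Y(t)=\|h(t)\|_2^2$. By Lemma \ref{lem;finite}, we can apply Lemma \ref{lem;critical} to $\mu(t)$ for almost every $t$. Our choices of $\ep_0$ and $\lambda$, together with Young's inequality, give
\begin{equation}\label{eq;absorb}
|Q_{\phi_\delta}(\mu)|\leq\frac12\|\nabla h\|_2^2+C_0^2\frac{M^2}{R^2}Y.
\end{equation}
The right-hand side is integrable in time and does not depend on $\delta$. We integrate \eqref{eq;identity} over an arbitrary subinterval of $[t_0,t_1]$ and let $\delta\to0$. By \eqref{eq;absorb} and Lemma \ref{lem;finite}, $Y$ is absolutely continuous and
\begin{equation*}
Y'+\|\nabla h\|_2^2\leq2C_0^2\frac{M^2}{R^2}Y\qquad\text{for a.e. }t.
\end{equation*}
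Nash's inequality gives $Y^2\leq C_1\|h\|_1^2\|\nabla h\|_2^2\leq C_1M^2\|\nabla h\|_2^2$. Hence
\begin{equation*}
Y'\leq-\alpha Y^2+\beta Y,\qquad\alpha=\frac1{C_1M^2},\quad\beta=2C_0^2\frac{M^2}{R^2}.
\end{equation*}
The function $\frac1{\alpha(t-t_0)}+\frac\beta\alpha$ is a supersolution of this inequality and tends to infinity as $t\searrow t_0$. It therefore dominates $Y$, that is,
\begin{equation*}
\|J_\lambda\mu(t)\|_2^2\leq C_1M^2\Bigl(\frac1{t-t_0}+2C_0^2\frac{M^2}{R^2}\Bigr),
\qquad t_0<t\leq t_1.
\end{equation*}
As $\lambda\to\infty$, $J_\lambda\mu(t)$ tends to $\mu(t)$ in the sense of distributions. This yields \eqref{eq;L2} and proves Theorem \ref{thm;criterion}. \qed

%
\section{Non-formation of atoms}
%
The second moment of an isolated cluster of one sign grows linearly in time, provided in the case of (K-S) that its mass is less than $8\pi$. Looking backward in time, such a cluster cannot be much smaller than the square root of its age. The next lemma makes this precise.

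\begin{lemma}\label{lem;virial}
For all $M,\eta>0$ there is $\gamma=\gamma(M,\eta)\in(0,1)$ with the following property. Let $r>0$, and let $\mu$ be a weak solution of (V) or (K-S) on $[t_0-r^2,t_0]$ with $\|\mu(t)\|\leq M$. Let $x_0\in\R^2$ and $\alpha=\mu(t_0)\bigl(B(x_0,\gamma r)\bigr)$. Suppose that
\begin{alignat}{1}
\label{eq;gap}
&|\mu(t_0)|\bigl(B(x_0,r/\gamma)\setminus B(x_0,\gamma r)\bigr)\leq\gamma,\\
\label{eq;sign}
&\mu^-(t)\bigl(B(x_0,r/\gamma)\bigr)\leq\gamma\qquad\text{for }t_0-r^2\leq t\leq t_0,
\end{alignat}
and, in the case of (K-S), that $\alpha\leq8\pi-\eta$. Then $\alpha<\eta$.
\end{lemma}
\begin{proof}
We may assume $x_0=0$ and $r=1$. Suppose that $\alpha\geq\eta$. Then
\begin{equation}\label{eq;c}
4\alpha-\frac\kappa{2\pi}\alpha^2\geq c:=\min\Bigl\{4\eta,\frac{\eta^2}{2\pi}\Bigr\}.
\end{equation}
We shall choose $L\geq2$ and $0<\tau\leq1$, and afterwards $\gamma\leq1/(2L)$. In this proof $C$ depends only on $M$, and $t$ ranges over $[t_0-\tau,t_0]$.

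By \eqref{eq;gap} and \eqref{eq;lip},
\begin{equation*}
|\la\mu(t),\chi_{1/2}\ra-\alpha|+|\la\mu(t),\chi_L\ra-\alpha|\leq C(\tau+\gamma).
\end{equation*}
The function $\zeta=\chi_L-\chi_{1/2}$ takes values in $[0,1]$ and vanishes outside $B_{1/\gamma}$. It equals $1$ on $\mathcal A=B_L\setminus B_1$ and equals $1-\chi_{1/2}$ on $B_1$. By \eqref{eq;sign},
\begin{equation*}
\la|\mu(t)|,\zeta\ra=\la\mu(t),\zeta\ra+2\la\mu^-(t),\zeta\ra\leq C(\tau+\gamma).
\end{equation*}
Putting $\alpha(t)=\mu(t)(B_1)$, we deduce that
\begin{equation}\label{eq;annulus}
|\mu(t)|(\mathcal A)+|\alpha(t)-\alpha|\leq C(\tau+\gamma).
\end{equation}

Now take $\psi(x)=|x|^2\chi(x)$ in (W). We have $\la\mu(t),\Delta\psi\ra\geq4\alpha(t)-C|\mu(t)|(\mathcal A)$. For the nonlinear term we distinguish four cases.
\begin{itemize}
\item If $x,y\in B_1$ and $x\neq y$, then $H_\psi(x,y)=-\kappa/(2\pi)$. Since $\mu\geq0$ when $\kappa=1$, these pairs contribute at least $-\kappa\alpha(t)^2/(2\pi)$.
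\item If $x$ or $y$ lies in $\mathcal A$, we use $|H_\psi|\leq C$.
\item If one point lies in $B_1$ and the other outside $B_L$, then $|H_\psi|\leq C/L$.
\item If both points lie outside $B_L$, then $H_\psi=0$.
\end{itemize}
Together with \eqref{eq;c} and \eqref{eq;annulus}, this gives
\begin{equation*}
\frac d{dt}\la\mu(t),\psi\ra\geq c-C\Bigl(\tau+\gamma+\frac1L\Bigr)\qquad\text{for a.e. }t.
\end{equation*}
Fix $L$ and $\tau$ so that $C(\tau+1/L)\leq c/4$, and require $C\gamma\leq c/4$. Since $0\leq\psi\leq4$, \eqref{eq;gap} and \eqref{eq;sign} imply
\begin{equation*}
\la\mu(t_0),\psi\ra\leq M\gamma^2+4\gamma,\qquad
\la\mu(t_0-\tau),\psi\ra\geq-4\gamma.
\end{equation*}
Therefore $c\tau/2\leq M\gamma^2+8\gamma$. This is false if $\gamma$ is small enough in terms of $M$ and $\eta$.
\end{proof}

%
\section{Completion of the proof of Theorem \ref{thm;NS}}
%
Existence and the stated properties follow from Proposition \ref{prop;GG} and Lemma \ref{lem;mild}. So let $\omega$ be an arbitrary weak solution of (V) on $[0,T]$, and put
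\begin{equation*}
n(t)=\|\omega(t)\|\leq M.
\end{equation*}
The function $n$ is lower semicontinuous. We call $t_0\in(0,T)$ regular if $\|\omega(t)\|_2$ is bounded on a neighborhood of $t_0$. Let $\Sigma$ be the set of the times in $(0,T)$ which are not regular. It is relatively closed in $(0,T)$.

\subsection{Points of continuity of the total variation}
\begin{lemma}\label{lem;usc}
If $t_0\in(0,T)$ and $\limsup\limits_{t\to t_0}n(t)\leq n(t_0)$, then $t_0$ is regular.
\end{lemma}
\begin{proof}
We first show that $\omega(t_0)$ has no atom. Otherwise, after a reflection if necessary, $\omega(t_0)(\{x_0\})=2\eta>0$ for some $x_0$. Let $\gamma=\gamma(M,\eta)$ be given by Lemma \ref{lem;virial}. Since $\omega^-(t_0)(\{x_0\})=0$, there is a closed disc $F$ of positive radius centered at $x_0$ with $\omega^-(t_0)(F)<\gamma$. By Lemma \ref{lem;strict}, $\omega^-(t)(F)<\gamma$ for all $t$ near $t_0$. Hence \eqref{eq;sign} holds for all small $r$. The left-hand side of \eqref{eq;gap} tends to zero with $r$, and $\omega(t_0)(B(x_0,\gamma r))$ tends to $2\eta$. This contradicts Lemma \ref{lem;virial}.

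Next we claim that there is $R>0$ such that $m_R(\omega(t))\leq\ep_0$ for all $t$ near $t_0$. If not, there are $t_k\to t_0$, $R_k\to0$ and $x_k\in\R^2$ with
\begin{equation*}
|\omega(t_k)|\bigl(B(x_k,R_k)\bigr)>\ep_0.
\end{equation*}
Suppose that $|x_k|\to\infty$ along a subsequence. Then Lemma \ref{lem;strict} gives $|\omega(t_0)|(\{|x|\geq L\})\geq\ep_0$ for every $L$, which is impossible. So a subsequence of $\{x_k\}$ converges to a point $x_*$. By Lemma \ref{lem;strict} again, every closed disc of positive radius centered at $x_*$ has $|\omega(t_0)|$-measure at least $\ep_0$. Then $x_*$ is an atom of $\omega(t_0)$, a contradiction.

The claim and Theorem \ref{thm;criterion} show that $t_0$ is regular.
\end{proof}

\subsection{Absence of singular times}
Let $(a,a')$ be a connected component of $(0,T)\setminus\Sigma$. By Lemma \ref{lem;mild}, $\omega$ belongs to $C\bigl((a,a')\,;\,L^1\cap L^\infty\bigr)$ and satisfies (IE) there. It is bounded in $L^1$ and tends to $\omega(a)$ weakly $*$ as $t\searrow a$. By Proposition \ref{prop;GG}, it coincides on $(a,a')$ with the global solution issued from $\omega(a)$ at time $a$. By weak $*$ continuity the two also coincide at $a'$. Consequently,
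\begin{equation}\label{eq;component}
n(t)\leq n(a)\quad\text{for }a<t<a',\qquad\qquad\lim_{t\nearrow a'}n(t)=n(a').
\end{equation}

Suppose that $\Sigma\neq\emptyset$. For rational $q$ the set $F_q=\{t\in\Sigma\,;\,n(t)\leq q\}$ is closed in $\Sigma$, so its boundary relative to $\Sigma$ is nowhere dense in $\Sigma$. Since $\Sigma$ is locally compact, Baire's theorem gives a point $t_0\in\Sigma$ which lies on none of these boundaries. Then $t_0$ is a relative interior point of $F_q$ for every rational $q>n(t_0)$. In other words,
\begin{equation}\label{eq;baire}
\text{for every }\eta>0,\quad n(t)\leq n(t_0)+\eta\quad\text{for all }t\in\Sigma\text{ close to }t_0.
\end{equation}

We extend \eqref{eq;baire} to all $t$ close to $t_0$. For $t\in(0,T)\setminus\Sigma$ let $a(t)$ be the left end point of the component containing $t$.
\begin{itemize}
\item If $t>t_0$, then $a(t)\in\Sigma$ and $t_0\leq a(t)<t$. So \eqref{eq;component} and \eqref{eq;baire} give $\limsup_{t\searrow t_0}n(t)\leq n(t_0)$.
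\item If $\Sigma$ accumulates at $t_0$ from the left, then $a(t)\in\Sigma$ for $t<t_0$ close to $t_0$, and $a(t)\to t_0$ as $t\nearrow t_0$. The same argument gives $\limsup_{t\nearrow t_0}n(t)\leq n(t_0)$.
\item If it does not, then $t_0$ is the right end point of a component, and $n(t)\to n(t_0)$ as $t\nearrow t_0$ by \eqref{eq;component}.
\end{itemize}
Thus Lemma \ref{lem;usc} applies, and $t_0$ is regular. This contradicts $t_0\in\Sigma$.

Hence $\Sigma=\emptyset$. The only component is then $(0,T)$, and we have seen that $\omega$ coincides on $(0,T]$ with the solution $\bar\omega$ of Proposition \ref{prop;GG}. Theorem \ref{thm;NS} is proved. \qed

%
\section{Completion of the proof of Theorem \ref{thm;KS}}
%
For (K-S) the condition \eqref{eq;sign} always holds, and Lemma \ref{lem;virial} yields a scale invariant bound.

\begin{lemma}\label{lem;spread}
For all $M,\eta>0$ there is $c_1\in(0,1)$ with the following property. If $\rho$ is a weak solution of (K-S) on $[t-\ell^2,t]$ with mass at most $M$, and $m_\ell(\rho(t))\leq8\pi-\eta$, then $m_{c_1\ell}(\rho(t))\leq\ep_0$.
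\end{lemma}
\begin{proof}
We may assume $\eta\leq\ep_0$. Take $\gamma=\gamma(M,\eta)$ and an integer $K\geq M/\gamma$. Fix $x_0\in\R^2$ and put $r_k=\gamma^{2k+1}\ell$ for $0\leq k\leq K$. The annuli $B(x_0,r_k/\gamma)\setminus B(x_0,\gamma r_k)$ are disjoint. Hence \eqref{eq;gap} holds at time $t$ with $r=r_k$ for some $k$. By Lemma \ref{lem;virial}, $\rho(t)(B(x_0,\gamma r_k))<\eta$. So we can take $c_1=\gamma^{2K+2}$.
\end{proof}

\begin{lemma}\label{lem;KSreg}
Let $\rho$ be a weak solution of (K-S) on $[0,T]$ and let $t_0\in[0,T]$. Suppose that all atoms of $\rho(t_0)$ have mass less than $8\pi$. Then there are $\tau>0$ and $C>0$, depending on $\rho$ and $t_0$, such that
\begin{equation*}
\|\rho(t)\|_2\leq Ct^{-1/2}\qquad\text{for }t\in(0,T]\text{ with }|t-t_0|\leq\tau.
\end{equation*}
\end{lemma}
\begin{proof}
By Lemma \ref{lem;atoms} there are $\eta,\ell>0$ with $m_{2\ell}(\rho(t_0))\leq8\pi-2\eta$. Apply \eqref{eq;lip} to the translates of $\chi_\ell$. We find $0<\tau\leq\ell^2$ such that $m_\ell(\rho(s))\leq8\pi-\eta$ for all $s\in[0,T]$ with $|s-t_0|\leq2\tau$.

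Let $t$ be as in the statement and put $\sigma=\min\{t/2,\tau\}$. Every $s\in[t-\sigma,t]$ satisfies $s\geq\sigma$ and $|s-t_0|\leq2\tau$. Lemma \ref{lem;spread}, with $\sqrt\sigma$ in place of $\ell$, gives $m_{c_1\sqrt\sigma}(\rho(s))\leq\ep_0$ for these $s$. Theorem \ref{thm;criterion} on $[t-\sigma,t]$ then gives $\|\rho(t)\|_2^2\leq C/\sigma$. Finally, $1/\sigma\leq(2+T/\tau)/t$.
\end{proof}

\subsection{Uniqueness; proof of (i)}
Let $\rho$ be a weak solution with $\rho(0)=\rho_0$. By Lemma \ref{lem;KSreg} with $t_0=0$,
\begin{equation*}
\|\rho(t)\|_{4/3}\leq\|\rho(t)\|_1^{1/2}\|\rho(t)\|_2^{1/2}\leq Ct^{-1/4}
\end{equation*}
for small $t>0$. By Lemma \ref{lem;mild}, $\rho$ is a mild solution near $t=0$. Proposition \ref{prop;BM} therefore shows the following: two weak solutions with the same initial value, all of whose atoms are smaller than $8\pi$, coincide for a short time.

Now let $\tilde\rho$ be any mild solution with $\tilde\rho(0)=\rho_0$, and let $t_1>0$ be the supremum of the times up to which $\rho=\tilde\rho$. By continuity $\rho(t_1)=\tilde\rho(t_1)$. This measure belongs to $L^{4/3}$, so it has no atom. If both solutions were defined beyond $t_1$, they would coincide on a longer interval. Hence they coincide wherever both are defined.

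In particular, all mild solutions with initial value $\rho_0$ are restrictions of a single maximal one $\bar\rho$, and $\rho=\bar\rho$ on $[0,T]\cap[0,T^*)$. For $0<t<T^*$ the measure $\bar\rho(t)$ has no atom, so $\bar\rho$ is smooth by Lemmas \ref{lem;KSreg} and \ref{lem;mild}. This proves (i).

\subsection{Global existence; proof of (ii) and of Corollary \ref{cor;chaos}}
Let $\|\rho_0\|\leq8\pi$ and suppose $T^*<\infty$. By \eqref{eq;lip}, $\bar\rho$ extends to a weak solution on $[0,T^*]$.

Assume first that all atoms of $\bar\rho(T^*)$ are smaller than $8\pi$. By Proposition \ref{prop;BM} we can continue $\bar\rho$ beyond $T^*$ as a weak solution. By Lemma \ref{lem;KSreg} the continuation is bounded in $L^2$ near $T^*$. By Lemma \ref{lem;mild} it is a mild solution on an interval longer than $[0,T^*]$, which is impossible.

Hence $\bar\rho(T^*)=8\pi\delta_{x_0}$ for some $x_0$. Choose $\phi\in C_b^\infty$ with $\phi=|x-x_0|^2$ on $B(x_0,1)$ and $\phi\geq1$ elsewhere. Put
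\begin{equation*}
Z(t)=\la\bar\rho(t),\phi\ra,\qquad\alpha(t)=\bar\rho(t)\bigl(B(x_0,1)\bigr)\leq8\pi.
\end{equation*}
The mass outside $B(x_0,1)$ is at most $Z(t)$. So (W) gives
\begin{equation*}
Z'(t)\geq4\alpha(t)-\frac{\alpha(t)^2}{2\pi}-CZ(t)\geq-CZ(t)\qquad\text{for a.e. }t.
\end{equation*}
Thus $e^{Ct}Z(t)$ is nondecreasing. Since $Z(T^*)=0$, we get $Z(0)=0$, that is, $\rho_0=8\pi\delta_{x_0}$. This contradicts the hypothesis on $\rho_0$. Therefore $T^*=\infty$, and Theorem \ref{thm;KS} is proved.

Finally, suppose (T). By (ii), every limit law of $\rho^N$ is the Dirac mass at $\bar\rho$. By tightness the whole sequence converges in law to $\bar\rho$. As the limit is deterministic, the convergence holds in probability. This proves Corollary \ref{cor;chaos}. \qed

\begin{thebibliography}{99}

\bibitem{BRZ} V. Barbu, M. R\"ockner and D. Zhang,
Uniqueness of distributional solutions to the 2D vorticity Navier-Stokes equation and its associated nonlinear Markov process, preprint (2023).

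\bibitem{BM} J. Bedrossian and N. Masmoudi,
Existence, uniqueness and Lipschitz dependence for Patlak-Keller-Segel and Navier-Stokes in $\R^2$ with measure-valued initial data,
Arch. Ration. Mech. Anal. \textbf{214} (2014), 717--801.

\bibitem{BA} M. Ben-Artzi,
Global solutions of two-dimensional Navier-Stokes and Euler equations,
Arch. Rational Mech. Anal. \textbf{128} (1994), 329--358.

\bibitem{BDP} A. Blanchet, J. Dolbeault and B. Perthame,
Two-dimensional Keller-Segel model: optimal critical mass and qualitative properties of the solutions,
Electron. J. Differential Equations (2006), No. 44.

\bibitem{BJW} D. Bresch, P.-E. Jabin and Z. Wang,
Mean field limit and quantitative estimates with singular attractive kernels,
Duke Math. J. \textbf{172} (2023), 2591--2641.

\bibitem{Brezis} H. Brezis,
Remarks on the preceding paper by M. Ben-Artzi,
Arch. Rational Mech. Anal. \textbf{128} (1994), 359--360.

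\bibitem{BC} H. Brezis and M. G. Crandall,
Uniqueness of solutions of the initial-value problem for $u_t-\Delta\varphi(u)=0$,
J. Math. Pures Appl. \textbf{58} (1979), 153--163.

\bibitem{CH} A. Cheskidov and H. Hou,
On non-uniqueness of mild solutions and stationary singular solutions to the Navier-Stokes equations, arXiv:2603.03666.

\bibitem{CL1} A. Cheskidov and X. Luo,
Sharp nonuniqueness for the Navier-Stokes equations,
Invent. Math. \textbf{229} (2022), 987--1054.

\bibitem{CL2} A. Cheskidov and X. Luo,
$L^2$-critical nonuniqueness for the 2D Navier-Stokes equations,
Ann. PDE \textbf{9} (2023), Paper No. 13.

\bibitem{Cottet} G.-H. Cottet,
\'Equations de Navier-Stokes dans le plan avec tourbillon initial mesure,
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{303} (1986), 105--108.

\bibitem{Delort} J.-M. Delort,
Existence de nappes de tourbillon en dimension deux,
J. Amer. Math. Soc. \textbf{4} (1991), 553--586.

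\bibitem{EM} G. Ega\~na Fern\'andez and S. Mischler,
Uniqueness and long time asymptotic for the Keller-Segel equation: the parabolic-elliptic case,
Arch. Ration. Mech. Anal. \textbf{220} (2016), 1159--1194.

\bibitem{FHM} N. Fournier, M. Hauray and S. Mischler,
Propagation of chaos for the 2D viscous vortex model,
J. Eur. Math. Soc. \textbf{16} (2014), 1423--1466.

\bibitem{FJ} N. Fournier and B. Jourdain,
Stochastic particle approximation of the Keller-Segel equation and two-dimensional generalization of Bessel processes,
Ann. Appl. Probab. \textbf{27} (2017), 2807--2861.

\bibitem{FT} N. Fournier and Y. Tardy,
A simple proof of non-explosion for measure solutions of the Keller-Segel equation,
Kinet. Relat. Models \textbf{16} (2023), 178--186.

\bibitem{Fujii} M. Fujii,
Sharp non-uniqueness for the Navier-Stokes equations in scaling critical spaces, arXiv:2602.19846.

\bibitem{GG} I. Gallagher and Th. Gallay,
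Uniqueness for the two-dimensional Navier-Stokes equation with a measure as initial vorticity,
Math. Ann. \textbf{332} (2005), 287--327.

\bibitem{GW} Th. Gallay and C. E. Wayne,
Global stability of vortex solutions of the two-dimensional Navier-Stokes equation,
Comm. Math. Phys. \textbf{255} (2005), 97--129.

\bibitem{GMO} Y. Giga, T. Miyakawa and H. Osada,
Two-dimensional Navier-Stokes flow with measures as initial vorticity,
Arch. Rational Mech. Anal. \textbf{104} (1988), 223--250.

\bibitem{Kato} T. Kato,
The Navier-Stokes equation for an incompressible fluid in $\R^2$ with a measure as the initial vorticity,
Differential Integral Equations \textbf{7} (1994), 949--966.

\bibitem{Meyer} Y. Meyer,
Wavelets, paraproducts, and Navier-Stokes equations,
Current Developments in Mathematics 1996, International Press, 105--212.

\bibitem{Nash} J. Nash,
Continuity of solutions of parabolic and elliptic equations,
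Amer. J. Math. \textbf{80} (1958), 931--954.

\bibitem{OT} T. Okabe and Y. Tsutsui,
Remark on the strong solvability of the Navier-Stokes equations in the weak $L^n$ space,
arXiv preprint (2017).

\bibitem{Poupaud} F. Poupaud,
Diagonal defect measures, adhesion dynamics and Euler equation,
Methods Appl. Anal. \textbf{9} (2002), 533--561.\bibitem{Radu} A. F. Radu,
Uniqueness in Lorentz spaces of the 2d Navier-Stokes equation, arXiv:2603.02354.

\bibitem{Schochet} S. Schochet,
The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation,
Comm. Partial Differential Equations \textbf{20} (1995), 1077--1104.

\bibitem{SS} T. Senba and T. Suzuki,
Weak solutions to a parabolic-elliptic system of chemotaxis,
J. Funct. Anal. \textbf{191} (2002), 17--51.

\bibitem{Tardy} Y. Tardy,
Weak convergence of the empirical measure for the Keller-Segel model in both subcritical and critical cases,
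Electron. J. Probab. \textbf{29} (2024).

\bibitem{Wei} D. Wei,
Global well-posedness and blow-up for the 2-D Patlak-Keller-Segel equation,
J. Funct. Anal. \textbf{274} (2018), 388--401.

\bibitem{Zhan} Z. Zhan,
Uniqueness of mild solutions to the Navier-Stokes equations in weak-type $L^d$ space, arXiv:2402.01174.

\end{thebibliography}
\end{document}
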